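\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P_n}
\newcommand{\lb}{\lambda}
\newcommand{\vps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\re}{\operatorname{Re}}
\numberwithin{equation}{section}

\title{A short proof of the polygonal Faber-Krahn inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
According to a conjecture of P\'olya and Szeg\H{o}, the regular $n$-gon has the lowest first Dirichlet eigenvalue among $n$-gons of given area. Bogosel and Bucur reduced each case $n\ge5$ to finitely many certified computations, and complete proofs were recently found by Wang and by Li. We give a shorter proof, which covers all $n\ge 5$, all simple polygons and the case of equality. The new observation is that, in conformal coordinates, the Green operator of the regular polygon is a completely monotone function of the number of sides. This reduces the convexity estimate at the center of the proof to a few evaluations which can be done by hand.
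\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a bounded open set $\Omega\subset\R^2$, let $\lb_1(\Omega)$ be the smallest number $\lb$ for which the problem
\[
\left\{\begin{array}{rcll}
-\Delta u&=&\lb u&\text{ in }\Omega,\\
u&=&0&\text{ on }\partial\Omega
\end{array}\right.
\]
has a nonzero solution. The product $|\Omega|\lb_1(\Omega)$ is scale invariant and, by the theorem of Faber and Krahn, it is minimal on discs. We write $\mathcal P_n$ for the class of simple polygons, convex or not, with at most $n$ sides, and $\Pp$ for a regular $n$-gon. The following question goes back to \cite[page 158]{PS}.

\medskip
\noindent{\bf P\'olya-Szeg\H{o} Conjecture (1951).} {\it The regular $n$-gons are the only minimizers of $|P|\lb_1(P)$ in $\mathcal P_n$.}
\medskip

Steiner symmetrization settles $n=3,4$ (see \cite{PS,He}). For each $n\ge5$, Bogosel and Bucur \cite{BB} showed that a proof can be reduced to finitely many certified computations, and that local minimality can be reduced to a single one. They carried out the latter for $5\le n\le8$ up to machine errors, and afterwards in interval arithmetic for $n=5,6$ \cite{BB2}. Convex polygons with many sides were treated by Cheng, Gui, Hu and Li \cite{CGHL}. In November 2026 the conjecture was proved by Wang \cite{Wang} and by Li \cite{Li}, and its analogue for the torsional rigidity by Wang and by Bogosel, Bucur and Fragal\`a \cite{BBF2}, who built on their local result \cite{BBF1}. These proofs have a common plan, related to the work of Solynin and Zalgaller on logarithmic capacity \cite{SZ}. The polygon is cut into cells, each cell is compared with an isosceles triangle, and a convexity property of these triangles with respect to the apex angle is used to add the inequalities. For the eigenvalue, the last step requires long quantitative estimates, and the authors of \cite{BBF2} ask for a transparent proof.

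The purpose of this paper is to give a short and self-contained proof of the following result.

\begin{thm}\label{main}
Let $n\ge5$ and $P\in\mathcal P_n$. Then
\[
|P|\lb_1(P)\ge|\Pp|\lb_1(\Pp),
\]
and equality holds only if $P$ is a regular $n$-gon.
\end{thm}

Both reductions of \cite{BB}, as well as the local minimality for $5\le n\le 8$, follow from Theorem \ref{main}. The numerical work that remains does not depend on $n$: it uses the first zero of the Bessel function $J_0$ and three values of the Gamma function, to a few digits. The shape Hessian is not needed, and we do not compute its eigenvalues.

We keep the plan described above. Here are its steps, with the origin of each of them.

\medskip
\noindent{\bf Step 1. (Partition of the polygon).} We cut $P$ into at most $n$ parts, made of convex cells whose openings are controlled by the mass of the first eigenfunction $u$. The construction is that of \cite{BBF2}, with the area replaced by the measure $u^2dx$. The idea of letting $u$ enter the partition is due to Wang, who uses the average of the two measures.

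\medskip
\noindent{\bf Step 2. (Comparison with an isosceles triangle).} Among convex cells of given area and opening, the isosceles triangle has the lowest mixed eigenvalue. This is proved in \cite{Wang} and \cite{Li}. We follow the Fourier argument of Li, in which we replace an averaging over a simplex and a stereographic projection by one M\"obius substitution.

\medskip
\noindent{\bf Step 3. (Convexity in the number of sides).} The sequence $|\Pp|\lb_1(\Pp)$ extends to a function $\Lambda(N)$ of a real variable $N>2$, and we need $\log\Lambda$ to lie above its tangent at $n$. As in \cite{Wang,Li}, we factor $\Lambda$ into an explicit area term and an eigenvalue. The difficulty is to bound the second derivative of this eigenvalue. Li, who proves that $\log\Lambda$ is convex for $N\ge4$, uses a complex perturbation analysis for small apex angles and separate arguments for the other acute angles and for the obtuse ones. Our main contribution is at this point. We show that the Green operator is completely monotone in $N$, and deduce that the second derivative at $N$ is controlled by the {\it value} of the eigenvalue at any $M<N$ (Lemma \ref{second}). It is then enough to know the eigenvalues of the equilateral triangle and of the square, together with a rough bound for large $M$.

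\medskip
The three steps occupy Sections \ref{s2}, \ref{s3} and \ref{s4}, which can be read independently once the notations of the first paragraphs are known. They are put together in Section \ref{s5}. We use no result from the recent papers quoted above.

\section{Partition of a polygon into convex cells}\label{s2}

A {\it cell} is a bounded open convex polygon $Q$ with a distinguished side, called the {\it base}. If $\beta,\beta'$ are the angles of $Q$ at the ends of the base, the {\it opening} of $Q$ is
\[
\alpha(Q)=\pi-\beta-\beta'<\pi .
\]
Note that $\beta+\beta'$ is the sum of the exterior angles at the other vertices. If $\alpha(Q)>0$, then $Q$ lies in the triangle with the same base and base angles, whose apex angle is $\alpha(Q)$.

\begin{prop}\label{partition}
Let $P\in\mathcal P_n$, let $u>0$ on $P$ with $\int_Pu^2dx=1$, and set $m(A)=\int_{A\cap P}u^2dx$. There exist at most $n$ disjoint nonempty open sets $P_i\subset P$, covering $P$ up to a null set, with the following property. Each $P_i$ has finitely many connected components, and each component $U$ is a cell with base contained in $\partial P$ and
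\[
\alpha(U)\ge2\pi\,m(P_i).
\]
\end{prop}

\begin{proof}
\noindent{\bf Step 1. Partition of the convex hull.} Let $H$ be the interior of the convex hull of $P$, with sides $S_1,\dots,S_r$, and let $h_i$ be the distance to the line containing $S_i$. For positive weights $w=(w_1,\dots,w_r)$ of sum $1$, set
\[
Q_i=\{x\in H:\ w_ih_i(x)<w_jh_j(x)\text{ for all }j\ne i\}.
\]
These are disjoint cells with bases $S_i$, which cover $H$ up to a null set. Each angle of $H$ is the sum of the base angles of the two cells meeting there, so $\sum_i\alpha(Q_i)=2\pi$. Hence the continuous functions $f_i(w)=\alpha(Q_i)-2\pi m(Q_i)$ have sum zero. We claim that they have a common zero.

For small $\vps>0$, let $\Pi$ be the nearest point projection on the simplex $\{w_i\ge\vps,\ \sum w_i=1\}$. By Brouwer's theorem, $w\mapsto\Pi(w-f(w))$ has a fixed point $w^\vps$. This point minimizes $w\mapsto f(w^\vps)\cdot w$ on the simplex, so
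\begin{equation}\label{vi}
f_j(w^\vps)=\min_if_i(w^\vps)\le0\qquad\text{whenever }w_j^\vps>\vps .
\end{equation}
Let $w^\vps\to w^0$ along a sequence $\vps\to0$, and let $I=\{j:w_j^0>0\}$. Assume that some index is not in $I$. Then $m(Q_j)\to0$ for $j\in I$, and the base angle of such a $Q_j$ tends to $0$ at any vertex shared with a side $S_i$, $i\notin I$. For a maximal run of $k$ consecutive indices in $I$, the sum of the openings therefore tends to $k\pi$ minus the sum of $k-1$ angles of $H$, which is at least $\pi$. This contradicts \eqref{vi}. So all $w^0_j$ are positive, $f_j(w^0)\le0$ for all $j$, and $f(w^0)=0$.

We take $w=w^0$ and discard the cells of zero mass, which do not meet $P$. We are left with at most $r$ disjoint cells $Q\subset H$, with bases on $\partial H$, which cover $P$ up to a null set and satisfy
\begin{equation}\label{prop}
\alpha(Q)=2\pi m(Q)>0 .
\end{equation}

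\noindent{\bf Step 2. Cuts through the other vertices.} Call a vertex of $P$ {\it bad} if it lies in one of the cells or in the relative interior of one of the bases. There are at most $n-r$ bad vertices. Let $X$ be one of them, let $Q$ be its cell, $[AB]$ the base, $\alpha$ the opening, and $OAB$ the triangle with the same base angles as $Q$.

For $\tau\in[0,\alpha]$, consider the ray from $O$ which meets $[AB]$ and makes the angle $\tau$ with $OA$. The parallel line through $X$ meets $[AB]$ at an interior point. It cuts $Q$ into a cell $Q_\tau$ of opening $\tau$, on the side of $A$, and a cell of opening $\alpha-\tau$. The continuous function $\tau-2\pi m(Q_\tau)$ is nonpositive at $0$ and nonnegative at $\alpha$. We cut at one of its zeros, and discard a piece if it has zero mass. Property \eqref{prop} is preserved, $X$ is no longer bad, and no vertex becomes bad. After at most $n-r$ cuts we have at most $n$ cells and no bad vertex. The sets $P_i$ are the intersections of these cells with $P$.

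\smallskip
\noindent{\bf Step 3. The components.} Let $Q$ be one of the final cells. The sides of $P$ which meet $Q$ cross it along disjoint chords. No chord ends in the relative interior of the base, since a side of $P$ which enters $H$ can touch $\partial H$ only at a vertex of $P$. The chords divide $Q$ into convex polygons, and one of them, $U_0$, is adjacent to the whole base. Every component $U$ of $Q\cap P$ is one of these polygons.

If $U=U_0$, the base of $Q$ lies in $\overline P\cap\partial H\subset\partial P$. We take it as the base of $U$, and $U\subset Q$ gives $\alpha(U)\ge\alpha(Q)$. Otherwise, one side of $U$ is a chord $e\subset\partial P$ which separates $U$ from $U_0$. Let $Q'$ be the part of $Q$ cut off by $e$ and containing $U$, and take $e$ as the base of both $U$ and $Q'$. The vertices of $Q'$ outside $e$ are vertices of $Q$ outside its base, with the same exterior angles. Hence $\alpha(U)\ge\alpha(Q')\ge\alpha(Q)$. We conclude by \eqref{prop}.
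\end{proof}

\section{Comparison of a cell with an isosceles triangle}\label{s3}

The mixed eigenvalue of a cell $Q$ is
\[
\mu(Q)=\min\Big\{\frac{\int_Q|\nabla v|^2dx}{\int_Qv^2dx}:\ v\in H^1(Q)\setminus\{0\},\ v=0\text{ on the base}\Big\}.
\]
For real $N>2$, let $T_N$ be an isosceles triangle with apex angle $2\pi/N$, the base being the opposite side, and set
\[
\Lambda(N)=N|T_N|\,\mu(T_N).
\]
By symmetry, the first eigenfunction of $\Pp$ restricts to a positive mixed eigenfunction on each of the $n$ triangles with apex at the center. Consequently
\begin{equation}\label{regular}
\Lambda(n)=|\Pp|\lb_1(\Pp).
\end{equation}

\begin{prop}\label{cell}
Let $N>2$ and let $Q$ be a cell with $\alpha(Q)\ge2\pi/N$. Then $N|Q|\mu(Q)\ge\Lambda(N)$. Equality holds only if $Q$ is similar to $T_N$, with corresponding bases.
\end{prop}

We first recall two classical identities, the complex beta integral and the star-triangle relation. Here $dz$ is the area measure on $\C$, and $\chi_{\xi,k}(z)=|z|^{i\xi}(z/|z|)^k$ for $\xi\in\R$, $k\in\Z$.

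\begin{lemma}\label{beta}
Let $a,b,q>0$ with $a+b+q=1$, and let $\kappa=(|k|+i\xi)/2$. Then
\[
B_{a,b}(\xi,k):=\int_\C\chi_{\xi,k}(z)|z|^{2a-2}|z-1|^{2q-2}dz
=\frac{\pi\Gamma(q)}{\Gamma(1-q)}\,\frac{\Gamma(a+\kappa)\,\Gamma(b+\bar\kappa)}{\Gamma(a+q+\kappa)\,\Gamma(b+q+\bar\kappa)} .
\]
\end{lemma}

\begin{proof}
The integral converges absolutely and is even in $k$, so let $k\ge0$. The integrand is $z^k|z|^{-2\beta}|z-1|^{-2\gamma}$, with $\beta=1-a+\bar\kappa$ and $\gamma=1-q$. Write $\Gamma(\beta)|z|^{-2\beta}=\int_0^\infty t^{\beta-1}e^{-t|z|^2}dt$, do the same for the last factor, and use
\[
\int_\C z^ke^{-t|z|^2-s|z-1|^2}dz=\frac{\pi}{s+t}\Big(\frac s{s+t}\Big)^ke^{-st/(s+t)} .
\]
The substitution $s=r\tau$, $t=r(1-\tau)$ gives
$\frac{\pi\Gamma(\beta+\gamma-1)}{\Gamma(\beta)\Gamma(\gamma)}\int_0^1\tau^{k-\beta}(1-\tau)^{-\gamma}d\tau$, which is the stated value.
\end{proof}

\begin{lemma}\label{star}
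Let $x_1,\dots,x_r\in\C$ be distinct and let $\delta_j>0$ with $\delta=\sum\delta_j<1$. There is a positive measure $\nu$, absolutely continuous if $r\ge2$, such that
\[
\prod_j|z-x_j|^{-2\delta_j}=\int_\C|z-w|^{-2\delta}d\nu(w)\qquad\text{for almost every }z.
\]
\end{lemma}

\begin{proof}
For $r=1$ take a Dirac mass. For $r=2$, substitute $y=\frac{(w-x_1)(z-x_2)}{(w-x_2)(z-x_1)}$ in the finite integral $c=\int_\C|y|^{2\delta_2-2}|y-1|^{-2\delta}dy$. This gives
\[
c\,|z-x_1|^{-2\delta_1}|z-x_2|^{-2\delta_2}=|x_1-x_2|^{2-2\delta}\int_\C|z-w|^{-2\delta}|w-x_1|^{2\delta_2-2}|w-x_2|^{2\delta_1-2}dw .
\]
The general case follows by merging the factors one at a time, using Tonelli's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cell}]
\noindent{\bf Step 1. Transfer to a strip.} Let $\pi a,\pi b$ be the base angles of $Q$, and $q=1-a-b$. By hypothesis $q\ge q_*:=2/N$. Map the upper half-plane conformally onto $Q$, so that the negative real axis goes to the base. By the Schwarz-Christoffel formula \cite{DT}, the Jacobian is proportional to
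\[
|z|^{2a-2}\prod_j|z-x_j|^{-2\delta_j},
\]
where the $x_j>0$ correspond to the vertices outside the base, $\pi\delta_j$ are the exterior angles there, and $\sum\delta_j=1-q$. Let $p$ be the probability measure on the whole of $\C$ with density proportional to this function. Let $p_*$ be the measure obtained for $T_N$, with the apex corresponding to $x_1=1$.

We extend test functions by reflection in the positive real axis and write $z=e^{x+iy}$, with $(x,y)\in S=\R\times(-\pi,\pi)$. The Dirichlet integral is conformally invariant, so
\begin{equation}\label{strip}
2|Q|\mu(Q)=\min\Big\{\frac{\int_S|\nabla U|^2dxdy}{\int|U|^2dp}:\ U\in H_0^1(S)\setminus\{0\},\ U\text{ even in }y\Big\},
\end{equation}
and similarly for $T_N$ and $p_*$. In particular, both denominators are continuous for the $H^1_0(S)$ norm.

\smallskip
\noindent{\bf Step 2. Fourier transforms.} Set $\widehat p(\xi,k)=\int\chi_{\xi,k}\,dp$. We claim that
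\begin{equation}\label{dom}
|\widehat p(\xi,k)|\le\widehat p_*(\xi,k),
\end{equation}
with strict inequality for $k=0$, $\xi\ne0$, unless $Q$ is similar to $T_N$ with corresponding bases. By Lemma \ref{star} and the substitution $z=wz'$,
\[
\widehat p(\xi,k)=\frac{B_{a,b}(\xi,k)}{B_{a,b}(0,0)}\cdot\frac{\int\chi_{\xi,k}(w)|w|^{-2b}d\nu(w)}{\int|w|^{-2b}d\nu(w)} .
\]
The second factor has modulus at most $1$. If $Q$ is not a triangle, then $\nu$ is absolutely continuous, and the modulus is less than $1$ for $k=0$, $\xi\neq0$. For the first factor, let $\kappa\ne0$ and
\[
\omega(x)=\frac d{dx}\log\frac{|\Gamma(x+\kappa)|}{\Gamma(x)}=\sum_{j\ge0}\Big(\frac1{x+j}-\re\frac1{x+j+\kappa}\Big),\qquad x>0 .
\]
Since $|x+j+\kappa|>x+j$, each term is positive and has positive second derivative. So $\omega$ is positive and strictly convex, and Lemma \ref{beta} gives
\[
-\log\frac{|B_{a,b}(\xi,k)|}{B_{a,b}(0,0)}=\int_0^q\big(\omega(a+t)+\omega(b+t)\big)dt
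\ge2\int_{(1-q)/2}^{(1+q)/2}\omega\ge2\int_{(1-q_*)/2}^{(1+q_*)/2}\omega ,
\]
with equality only if $a=b$ and $q=q_*$. The right hand side equals $-\log\widehat p_*(\xi,k)$, because $B_{a,a}$ is positive. The claim follows.

\smallskip
\noindent{\bf Step 3. Conclusion.} The functions admissible in \eqref{strip} are those of the form
\[
U=\sum_{k\in\Z+\frac12}\int_\R c(\xi,k)e^{i(\xi x+ky)}d\xi,\qquad c(\xi,-k)=c(\xi,k),
\]
whose energy $4\pi^2\sum_k\int(\xi^2+k^2)|c|^2d\xi$ is finite and nonzero. Let $U$ be a minimizer for $Q$, and let $V$ be the function with coefficients $|c|$. It is admissible and has the same energy. Let $U_R,V_R$ be the truncations to $|\xi|,|k|\le R$. Then
\[
\int|U_R|^2dp=\sum_{|k|,|k'|\le R}\ \iint_{[-R,R]^2}c(\xi,k)\,\overline{c(\xi',k')}\;\widehat p(\xi-\xi',k-k')\,d\xi d\xi',
\]
and likewise for $V_R$ and $p_*$. Therefore
\[
\int|V_R|^2dp_*-\int|U_R|^2dp\ge\sum_{|k|\le R}\ \iint_{[-R,R]^2}|c(\xi,k)c(\xi',k)|\,\big(\widehat p_*-|\widehat p|\big)(\xi-\xi',0)\,d\xi d\xi' ,
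\]
where we dropped the terms $k\ne k'$, which are nonnegative by \eqref{dom}. Letting $R\to\infty$ we get $\int|V|^2dp_*\ge\int|U|^2dp$, with strict inequality unless $Q$ is similar to $T_N$ with corresponding bases. It remains to use $V$ as a test function for $T_N$.
\end{proof}

\section{Convexity with respect to the number of sides}\label{s4}

This section is devoted to the proof of the following result.

\begin{prop}\label{support}
For every $n\ge5$ there exists $\sigma_n\le0$ such that
\[
\log\Lambda(N)>\log\Lambda(n)+\sigma_n(N-n)\qquad\text{for all }N>2,\ N\ne n .
\]
\end{prop}

\subsection{Conformal coordinates}
The Schwarz-Christoffel map $z\mapsto\int_0^z(1-y^N)^{-2/N}dy$ sends the sector $\{|z|<1,\ 0<\arg z<2\pi/N\}$ onto an isosceles triangle with apex angle $2\pi/N$. From now on $T_N$ is this triangle, and $L(N)=\mu(T_N)$. With $s=1/N$, its equal sides have length $\Gamma(1+s)\Gamma(1-2s)/\Gamma(1-s)$. The reflection formula then gives $N|T_N|=\pi Z(N)$, where
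\[
Z(N)=\frac{\Gamma(1+s)^2\,\Gamma(1-2s)}{\Gamma(1-s)^2\,\Gamma(1+2s)} .
\]
Let $J=j_{0,1}^2=5.783\ldots$ be the first eigenvalue of the unit disc, and set
\[
g(N)=\log Z(N),\qquad\ell(N)=\log\frac J{L(N)},\qquad\text{so that}\qquad\log\Lambda=\log(\pi J)+g-\ell .
\]
The function $g$ is explicit. By the product formula for $\Gamma$,
\begin{equation}\label{eta}
g(N)=\sum_{k\ge1}\eta(kN),\qquad\eta(x)=\log\frac{(x-1)^2(x+2)}{(x+1)^2(x-2)},\qquad\eta'(x)=\frac{-12}{(x^2-1)(x^2-4)} .
\end{equation}
The expansion of $-\eta'$ in powers of $1/x$ starts with $12x^{-4}$ and has nonnegative coefficients. Hence $\eta''(x)\ge48x^{-5}$ for $x>2$, and
\begin{equation}\label{gsecond}
g''(N)\ge\eta''(N),\qquad g''(N)\ge48\,\zeta(3)N^{-5}>57N^{-5}.
\end{equation}

To study $\ell$, we put $z=e^{-t+i\vphi/N}$. Functions on $T_N$ which are symmetric about the axis become functions of $t>0$ and $\vphi\in\R/2\pi\Z$, even in $\vphi$. The Dirichlet condition is at $t=0$. Denoting by a bar the mean in $\vphi$, the Rayleigh quotient is
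\begin{equation}\label{ray}
\frac{\int_0^\infty\big(\overline{v_t^2}+N^2\,\overline{v_\vphi^2}\big)dt}{\int_0^\infty e^{-2t}\,\overline{Wv^2}\,dt},\qquad W=|1-e^{-Nt+i\vphi}|^{-4/N}.
\end{equation}
The first eigenfunction is simple, hence symmetric, so the minimum of \eqref{ray} is $L(N)$.

Let $\mathcal H$ be the space of real $L^2$ functions of $(t,\vphi)$ which are even in $\vphi$. Let $G$ be the Green operator of $-\partial_t^2-N^2\partial_\vphi^2$, with the Dirichlet condition at $t=0$, and set
\[
K_N=w\,G\,w,\qquad w=e^{-t}\,W^{1/2}.
\]
Up to the change of variables and a unitary map, $K_N$ is the inverse of the mixed Laplacian on the symmetric functions of $T_N$. It is thus a compact, self-adjoint, nonnegative operator on $\mathcal H$. Its largest eigenvalue is simple and equal to $\rho(N)=1/L(N)$.

\subsection{Complete monotonicity}
A function of $N>2$ is {\it completely monotone} if it has the form $\int_{[0,\infty)}e^{-N\sigma}d\nu(\sigma)$ with $\nu\ge0$. Such a function is nonincreasing and, by H\"older's inequality, log-convex. The class is stable under products, and under convergent sums and integrals with nonnegative weights. For $v=\sum_kv_k(t)e^{ik\vphi}\in\mathcal H$, we write $v\succeq0$ if $v_k\ge0$ for all $k\in\Z$.

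\begin{lemma}\label{cm}
\begin{itemize}
\item[(i)] If $v\succeq0$ and $j\ge1$, then $N\mapsto\langle v,K_N^jv\rangle$ is completely monotone.
\item[(ii)] $K_N$ is analytic in $N$, and $\rho(N)$ has a unit eigenvector $v_N\succeq0$.
\item[(iii)] The function $\ell$ is convex and nonincreasing, and $0\le\ell\le\log(J/4)<0.37$.
\end{itemize}
\end{lemma}

\begin{proof}
On the $k$-th Fourier mode, $G$ has the kernel
\[
G_k(t,t')=\frac12\int_{|t-t'|}^{t+t'}e^{-|k|Nx}dx ,
\]
which is completely monotone in $N$. So are the Fourier coefficients $w_k(t)$ of $w$, as one sees by expanding the exponential in
\[
w=e^{-t}\exp\Big(\sum_{j\ne0}\frac{e^{-|j|Nt}}{|j|N}\,e^{ij\vphi}\Big).
\]
In the variables $(t,k)$, the operator $K_N$ has the kernel $\sum_lw_{k-l}(t)G_l(t,t')w_{l-k'}(t')$. This kernel is completely monotone in $N$, and (i) follows.

The kernel extends holomorphically to $\re N>2$, where its modulus is at most its value at $\re N$. Hence $K_N$ extends to a locally bounded, weakly holomorphic, and therefore holomorphic family of operators. Since the kernel is nonnegative for real $N$, replacing each $v_k$ by $|v_k|$ does not decrease $\langle v,K_Nv\rangle$. This proves (ii).

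Thus $\rho(N)$ is the supremum of $\langle v,K_Nv\rangle$ over unit vectors $v\succeq0$. By (i) it is nonincreasing and log-convex; this is the argument of Kingman \cite{Ki}. Since $\overline W\ge1$, testing \eqref{ray} with the first eigenfunction of the disc gives $L\le J$. Finally, let $h$ be the altitude of $T_N$. The one-dimensional Poincar\'e inequality on segments orthogonal to the base gives $L(N)\ge\pi^2/(4h^2)$. As $N\to2$,
\[
h=\cos(\pi s)\,\Gamma(1+s)\Gamma(1-2s)/\Gamma(1-s)\to\pi/4 .
\]
Since $L$ is nondecreasing, $L\ge4$.
\end{proof}

The second derivative of a completely monotone function is controlled by its values further to the left. The next lemma transfers this property to the first eigenvalue, by means of a high power of $K_N$.

\begin{lemma}\label{second}
If $N\ge4$ and $2<M<N$, then
\[
\ell''(N)\le\frac{e^{10\,\ell(M)}-1}{13\,(N-M)^2}.
\]
\end{lemma}

\begin{proof}
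\noindent{\bf Step 1. The spectral gap.} Rescale $T_N$ to have altitude $1$ and stretch one half of it onto $\{0<y<x<1\}$. The Rayleigh quotient becomes $\int(v_x^2+\cot^2(\pi/N)v_y^2)/\int v^2$, with $v=0$ on $x=1$. The test function $1-x$ shows that the first eigenvalue is at most $6$. The second one is at least its value for $N=4$. In that case, reflections identify the eigenfunctions with the Dirichlet eigenfunctions of $(-1,1)^2$ having all the symmetries of the square. Their eigenvalues are $\pi^2(i^2+j^2)/4$ with $i\le j$ odd, and the second one is $5\pi^2/2>24$. Therefore
\begin{equation}\label{gap}
0\le K_N\le\rho(N)/4\qquad\text{on the orthogonal of }v_N .
\end{equation}

\noindent{\bf Step 2. Differentiation.} The simple eigenvalue $\rho(x)$ and a unit eigenvector $v_x$ are analytic for $x$ near $N$ (see \cite[Chapter VII]{Ka}). We write $K,\rho,v$ for the values at $x=N$, with $v\succeq0$. Differentiating $K_xv_x=\rho(x)v_x$ and $\|v_x\|=1$, we find $v'\perp v$, $\rho'=\langle v,K'v\rangle$ and $(\rho-K)v'=(K'-\rho')v$. Consequently
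\begin{equation}\label{rho2}
\rho''=\langle v,K''v\rangle+2\langle v',(\rho-K)v'\rangle\ge\tfrac32\,\rho\,\|v'\|^2,
\end{equation}
by Lemma \ref{cm}(i) and \eqref{gap}. Now let $\Phi(x)=\langle v,K_x^{10}v\rangle$. Since $K_x$ is a nonnegative operator,
\[
\rho(x)^{10}\langle v,v_x\rangle^2\le\Phi(x)\le\rho(x)^{10},
\]
with equalities at $x=N$. Moreover $\langle v,v_x\rangle^2=1-\|v'\|^2(x-N)^2+o((x-N)^2)$. The lower bound and \eqref{rho2} give
\begin{equation}\label{lower}
\Phi''(N)\ge10\rho^9\rho''-2\rho^{10}\|v'\|^2\ge\tfrac{26}3\,\rho^9\rho'' .
\end{equation}

\noindent{\bf Step 3. Use of complete monotonicity.} For $y\ge0$ we have $y^2\le\frac23(e^y-1)$. Indeed, the two critical points of $e^y-1-\frac32y^2$ lie in $(0.5,1.55)$, and there this function equals $3y-1-\frac32y^2>0$. Write $\Phi(x)=\int e^{-x\sigma}d\nu(\sigma)$ and take $y=(N-M)\sigma$. We obtain
\[
(N-M)^2\,\Phi''(N)\le\tfrac23\big(\Phi(M)-\Phi(N)\big)\le\tfrac23\big(\rho(M)^{10}-\rho^{10}\big).
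\]
We combine this with \eqref{lower}, and use $\ell''\le\rho''/\rho$ and $\rho(M)/\rho=e^{\ell(M)-\ell(N)}\le e^{\ell(M)}$.
\end{proof}

\subsection{Estimates for the values of $\ell$}

\begin{lemma}\label{values}
We have $\ell(3)<0.029$, $\ell(4)<0.008$, and $\ell(N)\le2N^{-3}$ for $N\ge10$.
\end{lemma}

\begin{proof}
Recall that $e^\ell=\pi JZ/\Lambda$ and $J<5.784$. The eigenvalues of the equilateral triangle and of the square give $\Lambda(3)=4\pi^2/\sqrt3$ and $\Lambda(4)=2\pi^2$. From $\Gamma(\frac13)=2.67893\ldots$, $\Gamma(\frac23)=1.35411\ldots$ and $\Gamma(\frac14)=3.62560\ldots$ we get
\[
Z(3)=\frac{\Gamma(1/3)^3}{6\,\Gamma(2/3)^3}<1.291,\qquad Z(4)=\frac{\Gamma(1/4)^4}{16\pi^2}<1.095 ,
\]
and the first two bounds follow.

Let $N\ge10$ and $s=1/N$. For $0<\beta\le1$, the Taylor coefficients of $(1-y)^{-\beta}-1$ lie in $[0,\beta]$. By Parseval's identity,
\[
0\le\overline W-1\le\frac{4s^2}{e^{2Nt}-1},\qquad\overline{W^2}-1\le\frac{16s^2}{e^{2Nt}-1}.
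\]
Let $A=\sum_{k\ne0}W_ke^{ik\vphi}/(ik)$, so that $A_\vphi=W-\overline W$. By the Cauchy-Schwarz inequality, $A^2\le\frac{\pi^2}3(\overline{W^2}-1)$. An integration by parts in $\vphi$ gives, for every test function $v$,
\[
\overline{Wv^2}=\overline W\;\overline{v^2}-2\,\overline{Avv_\vphi}
\le\overline{v^2}+\frac{N^2}J\,\overline{v_\vphi^2}+\frac{4s^2+\frac{16}3\pi^2Js^4}{e^{2Nt}-1}\,\overline{v^2}.
\]
We multiply by $e^{-2t}\le1$ and integrate in $t$. For the first term we use the radial inequality of the disc, $J\int e^{-2t}v^2dt\le\int v_t^2dt$. For the last one we use $v(t,\vphi)^2\le t\int_0^\infty v_t^2dt$ and $\int_0^\infty t\,(e^{2Nt}-1)^{-1}dt=\pi^2s^2/24$. In view of \eqref{ray} and of $J<6$,
\[
\ell(N)\le\frac J{L(N)}-1\le\frac{\pi^2}6Js^4+\frac{2\pi^4}9J^2s^6\le(\pi^2s+8\pi^4s^3)\,s^3\le2s^3 .\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{support}}
Set $\sigma_n=(g-\ell)'(n)$.

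\smallskip
\noindent{\bf The case $N\ge4$.} We apply Lemmas \ref{second} and \ref{values} with three choices of $M$. For fixed $M$, the function $N^5/(N-M)^2$ first decreases and then increases, so on an interval it is largest at an endpoint. We obtain
\[
N^5\ell''(N)\le\left\{\begin{array}{lll}
\dfrac{e^{0.29}-1}{13}\cdot\dfrac{10^5}{7^2}<53&\text{ for }4\le N\le10&(M=3),\\[10pt]
\dfrac{e^{0.08}-1}{13}\cdot\dfrac{17^5}{13^2}<54&\text{ for }10\le N\le17&(M=4),\\[10pt]
\dfrac{20\,e^{0.02}}{13\,(2/5)^2(3/5)^3}<46&\text{ for }N\ge17&(M=3N/5).
\end{array}\right.
\]
By \eqref{gsecond}, the function $g-\ell$ is strictly convex on $[4,\infty)$. This gives the required inequality for $N\ge4$. As $g-\ell$ is also bounded there, $\sigma_n\le0$.

\smallskip
\noindent{\bf The case $2<N\le4$.} Since $\ell(n)\ge0$, $\ell'(n)\le0$ and $N<n$, we have
\[
\log\Lambda(N)-\log\Lambda(n)-\sigma_n(N-n)\ge g(N)-g(n)-g'(n)(N-n)-\ell(N).
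\]
By \eqref{eta} and \eqref{gsecond},
\[
g(N)-g(n)-g'(n)(N-n)\ge\int_N^5(x-N)\eta''(x)dx=\eta(N)-\log\frac{28}{27}-\frac{5-N}{42}=:D(N).
\]
It remains to see that $D>\ell$. Both functions are convex. We bound $D$ from below by its tangents at $4$ and $3$, using $\eta(4)=\log\frac{27}{25}$, $\eta'(4)=-\frac1{15}$, $\eta(3)=\log\frac54$ and $\eta'(3)=-\frac3{10}$. We bound $\ell$ from above by its chords, using Lemmas \ref{cm}(iii) and \ref{values}. This gives
\begin{align*}
D(N)&\ge0.016+0.042\,(4-N)>0.008+0.021\,(4-N)\ge\ell(N)&&\text{for }3\le N\le4,\\
D(N)&\ge0.139+0.276\,(3-N)>0.029+0.341\,(3-N)\ge\ell(N)&&\text{for }2<N\le3,
\end{align*}
and the proof is complete.\hfill$\square$

\section{Proof of the conjecture}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
\noindent{\bf Step 1. The inequality.} Let $u>0$ be the first eigenfunction of $P$, normalized in $L^2$, and let $P_1,\dots,P_k$, with $k\le n$, be given by Proposition \ref{partition}. Put $m_i=m(P_i)$ and $N_i=1/m_i$. Then $\sum m_i=1$ and $\sum m_iN_i=k$. Each component $U$ of $P_i$ satisfies $\pi>\alpha(U)\ge2\pi/N_i$, so $N_i>2$. Since $u$ vanishes on the base of $U$, Proposition \ref{cell} gives
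\begin{equation}\label{local}
\int_U|\nabla u|^2dx\ge\mu(U)\int_Uu^2dx\ge\frac{m_i\Lambda(N_i)}{|P_i|}\int_Uu^2dx .
\end{equation}
We add these inequalities and use twice the inequality between the arithmetic and geometric means with weights $m_i$:
\begin{equation}\label{means}
\lb_1(P)\,|P|\ge\Big(\sum_im_i\,\frac{m_i\Lambda(N_i)}{|P_i|}\Big)\Big(\sum_im_i\,\frac{|P_i|}{m_i}\Big)\ge\prod_i\Lambda(N_i)^{m_i}.
\end{equation}
By Proposition \ref{support},
\begin{equation}\label{last}
\sum_im_i\log\Lambda(N_i)\ge\log\Lambda(n)+\sigma_n(k-n)\ge\log\Lambda(n).
\end{equation}
In view of \eqref{regular}, this is the desired inequality.

\smallskip
\noindent{\bf Step 2. The case of equality.} Equality in \eqref{last} forces $N_i=n$ for all $i$, so $k=n$. Equality in \eqref{means} then gives $|P_i|=|P|/n$. Equality in \eqref{local} shows that each $P_i$ is connected, that it is similar to $T_n$, and that $u$ is a first mixed eigenfunction of $P_i$. Thus $P$ is tiled by $n$ copies of the central triangle of the regular $n$-gon of area $|P|$.

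No segment of $\partial P$ can lie on one of the two equal sides of a triangle $P_i$. Indeed, both $u$ and its normal derivative would vanish there, contrary to Hopf's lemma. Hence $\partial P$ is covered by the $n$ bases, and the perimeter of $P$ does not exceed that of the regular $n$-gon of the same area. By the equality case of the classical isoperimetric inequality in $\mathcal P_n$, the polygon $P$ is a regular $n$-gon.
\end{proof}

\begin{rem}
We saw that $\log\Lambda$ is strictly convex and bounded on $[4,\infty)$. Hence $|\Pp|\lb_1(\Pp)$ is strictly decreasing and log-convex for $n\ge4$. These properties were first obtained with computer assistance by Dahne, G\'omez-Serrano and Pech-Alberich \cite{DGP}, and they are also proved in \cite{Li}.
\end{rem}

\end{document}
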